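\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,lmodern}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\Z}{\mathbb Z}
\newcommand{\kk}{\mathfrak k}
\newcommand{\K}{\mathcal K}
\newcommand{\dE}{\mathsf E}
\newcommand{\dW}{\mathsf W}
\newcommand{\dN}{\mathsf N}
\newcommand{\dS}{\mathsf S}
\newcommand{\op}{{\langle}}
\newcommand{\cl}{{\rangle}}

\begin{document}
\title{Undecidability of the Domino Problem for Homogeneous Tilings and Hyperbolic Convex Monotiles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An edge-to-edge tiling by regular polygons is homogeneous, or semi-regular, if the same cyclic sequence of polygons surrounds each vertex. We prove that no algorithm decides whether a cyclic tuple is the type of a homogeneous tiling of the hyperbolic plane, and that none decides whether a single convex polygon tiles the hyperbolic plane. In both settings the finite Heesch numbers outgrow every computable function. We also obtain a strongly aperiodic vertex type and a strongly aperiodic convex monotile.
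\end{abstract}

\section{Introduction}

The domino problem for a class of tiling rules asks for an algorithm that tells whether a given rule admits a tiling. Berger \cite{Berger} showed that there is none for Wang tiles in the Euclidean plane. For finite protosets in the hyperbolic plane $\HH$, Robinson \cite{Robinson} proved undecidability when one tile is prescribed, and Kari \cite{Kari} and Margenstern \cite{Margenstern} proved it in general.

Recent Euclidean work has reduced the number of prototiles to two polygons in the plane \cite{Stade} and to one polycube in space \cite{DL}. For convex Euclidean polygons, undecidability is known when the number of prototiles is unrestricted \cite{Dz}. This paper treats two of the most restricted hyperbolic versions of the problem: a single vertex type, and a single convex tile.

\subsection{Homogeneous Tilings}

Let $\kk=[k_1,\dots,k_d]$ be a cyclic tuple of integers $k_i\ge3$ with $\sum_i(1-2/k_i)>2$. A \emph{homogeneous tiling of type $\kk$} is an edge-to-edge tiling of $\HH$ by regular polygons in which the polygons at each vertex have sizes $k_1,\dots,k_d$, in clockwise or counterclockwise order.

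Datta and Gupta \cite{DG} gave sufficient conditions for such a tiling to exist, and asked whether existence is decidable. Maiti \cite{Maiti} suggested that it may not be. We confirm this.

\begin{theorem}\label{main}
From a Turing machine $M$ one can compute a cyclic tuple $\kk(M)$ of odd integers which is the type of a homogeneous tiling of $\HH$ if and only if $M$ does not halt on the empty input. In particular, the domino problem for homogeneous tilings is undecidable.
\end{theorem}

\subsection{The Heesch Problem}

Heesch numbers record how late a failure to tile can appear.

\begin{definition}[Heesch Number]
A \emph{$0$-layer patch} of type $\kk$ consists of the $d$ faces around one vertex. An \emph{$n$-layer patch} arises from an $(n-1)$-layer patch by completing every boundary vertex to type $\kk$. The \emph{Heesch number} $\mathcal H(\kk)$ is the supremum of the $n$ for which an $n$-layer patch exists. For a polygon $P$, the Heesch number $\mathcal H(P)$ is the supremum of the numbers of successive coronas of congruent copies that can surround $P$.
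\end{definition}

By compactness, a Heesch number is infinite exactly when a tiling exists. For tuples this is K\"onig's lemma. For polygons it is the Extension Theorem \cite[Theorem 3.8.1]{GS}, whose proof applies in $\HH$.

Tarasov \cite{Tarasov} found non-convex hyperbolic tiles with arbitrarily large finite Heesch numbers, and Ba\v si\'c \cite{Basic} has found such tiles in Euclidean $3$-space. The work closest to ours is that of Maiti \cite{Maiti}. For every $n$ he constructs a tuple of length $9n^2+25n$ with Heesch number $n$, and a convex monotile with Heesch number $n$. Tuples of length at most $d$ thus reach Heesch number about $\sqrt d/3$. We replace this rate by an arbitrary computable function, although we do not prescribe the exact value.

\begin{theorem}\label{heesch}
Let $f:\mathbb N\to\mathbb N$ be computable. For every sufficiently large $d$ there is a cyclic tuple $\kk$ of length at most $d$ with $f(d)<\mathcal H(\kk)<\infty$.
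\end{theorem}

Both theorems have counterparts for one convex tile. Here reflected copies are allowed, and tilings need not be edge-to-edge. A polygon is presented by the coordinates of its vertices in the Klein model, which will be algebraic numbers.

\begin{theorem}\label{convex}
From a Turing machine $M$ one can compute a convex polygon $P(M)\subset\HH$, with all angles in $\{2\pi/7,\,2\pi/11,\,2\pi/13\}$, which tiles $\HH$ if and only if $M$ does not halt on the empty input. For every computable $f$ and every sufficiently large $d$, one of these polygons has at most $d$ sides and satisfies $f(d)<\mathcal H(P(M))<\infty$.
\end{theorem}

The proofs take place in the dual tiling and have three ingredients. First, we run a machine with two stacks along the rows of a plane map, using an alphabet that does not depend on the sizes of the faces or the degrees of the vertices. Second, we make one polygon enforce these rules. The key fact is that, for odd $k\ge5$, a closed walk of length $k$ on a cycle of length $k-2$ has exactly one step against the majority direction. This singles out one corner at each vertex, and the data of that corner can then be ignored. Third, we encode all matching conditions by face sizes. A $k$-gon needs about $Ck$ distinguishable neighbours, with $C$ large, while fewer than $k$ smaller sizes exist. The divergence of the harmonic series lets us overcome this shortage.

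Reducing from the immortality problem along the rows of a hyperbolic tiling is Kari's idea \cite{Kari}; his arithmetic encoding is replaced here by nested brackets. Letting one polygon act in many ways according to its rotation goes back to \cite{OneTile}; see also \cite{Stade}. The design in which no single corner determines the data at its vertex was suggested by the proof systems of \cite{IKOS}. From \cite{Maiti} we take the use of odd faces as the source of rigidity, and of prime angles to control tilings by a convex tile.

\subsection{Aperiodicity in the Hyperbolic Plane}

A vertex type or protoset that admits tilings is \emph{weakly aperiodic} if none of them has a cocompact symmetry group, and \emph{strongly aperiodic} if none of them has a symmetry of infinite order. Margulis and Mozes \cite{MM} constructed weakly aperiodic convex monotiles. Maiti \cite{Maiti} gave examples with angles in $\pi\mathbb Q$, as well as weakly aperiodic vertex types. Goodman-Strauss \cite{CGS} constructed a strongly aperiodic set of tiles in $\HH$. To our knowledge, neither of the following objects was previously known to exist.

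\begin{theorem}\label{aperiodic}
There is a strongly aperiodic vertex type. There is also a strongly aperiodic convex monotile in $\HH$ with all angles in $\{2\pi/7,\,2\pi/11,\,2\pi/13\}$.
\end{theorem}

\section{Preliminaries}

A \emph{plane map} is a locally finite decomposition of the plane into polygons glued side to side. A \emph{dart} is a directed edge. When the plane is oriented, we identify a side of a face with the dart that has the face on its left.

The dual of a homogeneous tiling of type $\kk$ is a plane map in which the vertices of every face have degrees $k_1,\dots,k_d$ in cyclic order. Conversely, given such a map, one can glue regular polygons in the dual pattern. The result is a complete simply connected hyperbolic surface, and hence a homogeneous tiling of $\HH$ \cite[\S2]{DG}.

\begin{definition}[Program]
A \emph{program} is a finite directed graph with at least one arc, in which each arc carries an instruction ``push $a$ on stack $j$'' or ``pop $a$ from stack $j$''. Here $j\in\{1,2\}$, and $a$ belongs to a finite alphabet. Along a directed path, match the pushes and pops of each stack as opening and closing parentheses. The path is \emph{consistent} if the two instructions in every matched pair have the same symbol. Unmatched instructions are unrestricted, and a path may repeat arcs.
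\end{definition}

We use Hooper's theorem \cite{Hooper}: from a Turing machine $M$ one can compute a Turing machine $M'$ which has an immortal configuration if and only if $M$ does not halt on the empty input. A configuration may have arbitrary infinite tape contents, and is \emph{immortal} if $M'$ never halts from it.

\begin{lemma}\label{hooper}
From $M$ one can compute a program $\Pi(M)$ which has an infinite consistent path if and only if $M$ does not halt on the empty input.
\end{lemma}

\begin{proof}
Store the left and right parts of the tape of $M'$ on stacks $1$ and $2$. Take a node $(p,j)$ for each state $p$ and stack $j$, meaning that the scanned cell is on top of stack $j$. Suppose that $M'$, reading $a$ in state $p$, writes $a'$ and enters state $p'$. From $(p,j)$ draw an arc popping $a$ from stack $j$ to a new auxiliary node. If the head moves right, continue to $(p',2)$ by an arc pushing $a'$ on stack $1$. If it moves left, continue to $(p',1)$ by an arc pushing $a'$ on stack $2$. Add an isolated arc if there are no others.

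A path is consistent exactly when it can be executed from some initial contents of two infinite stacks, since the unmatched pops read successive initial symbols. So an infinite consistent path exists exactly when $M'$ has an immortal configuration.
\end{proof}

From now on a program $\Pi$ is fixed.

\subsection{Stacks along Rows}

\begin{definition}[$\Pi$-Labelling]\label{labelling}
Consider an oriented plane map in which every face has at least five sides, exactly one of them marked. A \emph{$\Pi$-labelling} declares each edge to be \emph{horizontal}, with darts $\dE$ and $\dW$, or \emph{vertical}, with darts $\dS$ and $\dN$. Every edge carries an arc of $\Pi$. In addition:
\begin{itemize}[nosep]
\item a vertical edge carries, for $j=1,2$, an entry $\beta_j$ which is empty, an opening bracket $\op_a$ with a stack symbol $a$, or a closing bracket $\cl$;
\item a horizontal edge carries two bits $m,w$ and, for $j=1,2$, a pair $g_j\in\{\op,\cl\}^2$.
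\end{itemize}
The \emph{label} of a dart is its letter together with the data of its edge. A label is \emph{marked} if its letter is $\dE$ and $m=1$. We require the darts with marked labels to be exactly the marked sides.

The darts leaving a vertex must read, counterclockwise, $\dW\dS^r\dE$ or $\dW\dS^r\dE\dN$ with $r\ge2$. The vertex is called \emph{plain} in the first case and a \emph{seam} in the second. Their labels must satisfy the following rules, for $j=1,2$.
\begin{enumerate}[label=(R\arabic*)]
\item The darts $\dW$, $\dE$ and all $\dS$-darts carry the same arc $\tau$. At a seam, $\tau$ begins where the arc carried by $\dN$ ends.
\item At a plain vertex, $w(\dE)\le w(\dW)$ unless $m(\dE)=1$. At a seam, $w(\dW)=1$ and $w(\dE)=0$.
\item Let $\beta=\beta_j(\dN)$ at a seam, and let $\beta$ be empty at a plain vertex. If $\beta$ is empty, then $g_j(\dW)=g_j(\dE)$. Otherwise the second entry of $g_j(\dW)$ and the first entry of $g_j(\dE)$ both equal $\beta$, with any subscript removed. We call $\beta$ \emph{inner} if it is opening and $g_j(\dE)=(\op,\cl)$, or closing and $g_j(\dW)=(\op,\cl)$.
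\item The entry $\beta_j$ is empty on all $\dS$-darts, with two exceptions. At a plain vertex where $\tau$ pushes $a$ on stack $j$, the first two $\dS$-darts carry $\op_a$ and $\cl$, in this order. At a seam, the first $\dS$-dart carries $\beta$, unless $\tau$ pops from stack $j$ and $\beta$ is inner. In that event $\beta$ is \emph{erased}, and if $\beta=\op_a$ then $\tau$ must pop the symbol $a$.
\end{enumerate}
\end{definition}

The $\dE$-darts form disjoint directed lines or cycles, which we call \emph{rows}. By (R1), a row $R$ carries a single arc $\tau(R)$.

\begin{lemma}\label{rows}
Every $\Pi$-labelling has the following properties.
\begin{enumerate}[label=(\alph*),nosep]
\item The boundary of a face is either a row, or reads $\dS\dE^r\dN$ or $\dS\dE^r\dN\dW$ with $r\ge2$.
\item The $\dS$-darts leaving a row $R$ end at the seams of a single row $R^+$, bijectively and in the same order. Consecutive seams are separated by a plain vertex.
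\item For every row $R$, the arcs $\tau(R),\tau(R^+),\tau(R^{++}),\dots$ form a consistent path.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Walk around a face, keeping it on the left. The order of darts at a vertex shows that $\dE$ is followed by $\dE$ at a plain vertex and by $\dN$ at a seam. Likewise $\dN$ is followed by $\dS$ or $\dW$, $\dW$ by $\dS$, and $\dS$ by $\dE$. Hence the boundary is a row or a concatenation of words of the two stated forms. By (R2), the bit $w$ changes from $0$ to $1$ within each such word, so each contains a marked side. There is therefore only one. We have $r\ge2$ because the face has at least five sides.

(b) Let $\delta,\delta'$ be consecutive $\dS$-darts leaving $R$. The boundary of the face on the left of $\delta$ contains the reverse of $\delta'$, then possibly a $\dW$-dart of $R$, then $\delta$. By (a), the remainder is a path of at least two $\dE$-darts from the head of $\delta$ to the head of $\delta'$, with plain inner vertices. These paths concatenate to a whole row.

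(c) The arcs form a path by (R1). Fix a stack $j$. By (b), the brackets leaving one row arrive at distinct seams of the next, in the same order. By (R3), the pair $g_j$ between two consecutive arriving brackets records their shapes. Thus a push of $a$ on stack $j$ inserts one or more pairs $\op_a\cl$ between any two consecutive brackets. At a pop from stack $j$, an opening bracket with a successor is erased exactly when the successor is closing. A closing bracket with a predecessor is erased exactly when the predecessor is opening. Instructions for the other stack change nothing.

Suppose that some row pushes $a$ on stack $j$. It has a plain vertex by (a). Follow the pair created there through the subsequent rows, and let $u$ be the finite word formed by this pair and all brackets between its members. After a further push, each old opening bracket of $u$ is followed by a new opening bracket, and each old closing bracket is preceded by a new closing bracket. A pop applied to the resulting word erases exactly the new brackets. By induction, a sequence of instructions whose pushes and pops on stack $j$ are all matched with one another restores $u$. So $u=\op_a\cl$ on arrival at the pop matching the original push, if there is one. By (R4), that pop has symbol $a$.
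\end{proof}

At any vertex, all $\dS$-darts after the second have the same label. The words of labels allowed at a vertex, read counterclockwise from $\dW$, therefore form a regular language. We can thus compute a finite set $Q$, a map $\ell$ from $Q$ to the labels, and sets $I,F\subset Q$ and $\Delta\subset Q^2$ with the following property. Call $q_1,\dots,q_k$ a \emph{run} if $q_1\in I$, $q_k\in F$ and every $(q_t,q_{t+1})$ lies in $\Delta$. Then the allowed words are exactly the words $\ell(q_1)\cdots\ell(q_k)$ given by runs.

\subsection{Local Forcing and Extension Mechanisms}

We next describe the data to be written on a polygon. Its boundary is directed, so each corner has an incoming and an outgoing side. At a vertex of a tiling, all corners but one will spell out a run.

\begin{definition}[States and Junctions]
A \emph{state} is a tuple
\[
s=(\varepsilon_s,\chi_s,\pi_s,q_s,q'_s),\qquad \varepsilon_s=\pm1,\quad \chi_s\in\Z/3,\quad \pi_s\in\Z/2,\quad (q_s,q'_s)\in\Delta .
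\]
An ordered pair of states $(s,t)$ is a \emph{junction} in the following three mutually exclusive cases.
\begin{enumerate}[label=(J\arabic*),nosep]
\item $\varepsilon_s=\varepsilon_t$, $\chi_s=\chi_t$, $\pi_s\ne\pi_t$ and $q'_s=q_t$. Its \emph{value} is $q_t$.
\item $\varepsilon_s\ne\varepsilon_t$, $\chi_s=\chi_t+1$, $\pi_t=0$ and $q_t\in I$. Its value is $q_t$.
\item $\varepsilon_s\ne\varepsilon_t$, $\chi_t=\chi_s+1$, $\pi_s=1$ and $q'_s\in F$. Its value is $q'_s$.
\end{enumerate}
\end{definition}

We apply this to two corners at a vertex whose common edge is incoming for $s$ and outgoing for $t$.

\begin{definition}[Side Data]
A \emph{side datum} is a tuple $(s,t,o,b,m)$, where $s,t$ are states, $o\in\{\downarrow,\uparrow\}$ and $b,m\in\{0,1\}$. Let $\Lambda$ be the set of side data. Two data $(s,t,o,b,m)$ and $(\tilde s,\tilde t,\tilde o,\tilde b,\tilde m)$ \emph{fit} if:
\begin{itemize}[nosep]
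\item $o\ne\tilde o$ and $b=\tilde b$;
\item $(\tilde t,s)$ and $(t,\tilde s)$ are junctions, say with values $q$ and $\tilde q$;
\item $\ell(q)$ and $\ell(\tilde q)$ have opposite letters and the same edge data;
\item $\ell(q)$ is marked exactly when $m=1$, and $\ell(\tilde q)$ is marked exactly when $\tilde m=1$.
\end{itemize}
Fix a state $s_*$ with $\varepsilon=-1$, and put
\[
\nu_0=(s_*,s_*,\downarrow,0,0),\qquad \nu_1=(s_*,s_*,\uparrow,1,0).
\]
Write $\lambda\approx\lambda'$ if $\lambda=\lambda'$, or $\lambda$ fits $\lambda'$, or one of them fits $\nu_0$ and the other fits $\nu_1$.
\end{definition}

The relation $\approx$ is reflexive and symmetric. In its first two cases the entries $b$ are equal, and in the third they differ. Note that the finite set $\Lambda$ depends only on $\Pi$.

\begin{definition}[Palette]
A \emph{palette} is a finite set $\K=\K_0\sqcup\K_1\sqcup\K_2$ of \emph{kinds}, with \emph{classes} indexed modulo $3$. Each $\kappa\in\K_i$ has an odd \emph{degree} $k(\kappa)\ge7$, a \emph{bit} $b(\kappa)\in\{0,1\}$, and a set of \emph{children} in $\K_{i+1}$. We call $\kappa$ a \emph{parent} of each of its children. Every child $\kappa'$ of $\kappa$ is assigned a \emph{message}
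\[
\mu_\kappa(\kappa')\in\Z/(k(\kappa)-2)\times\Lambda .
\]
We require the following.
\begin{enumerate}[label=(P\arabic*),nosep]
\item Every kind has a child with any prescribed message and any prescribed bit.
\item A distinguished kind $\kappa_*\in\K_0$ is a child of every $\kappa\in\K_2$, with message $(1-b(\kappa),\nu_{b(\kappa)})$.
\end{enumerate}
\end{definition}

In a \emph{decorated polygon}, every corner has a kind and a state, and every side is marked or unmarked. The two ends of each side must be a parent and one of its children. The datum $(s,t,o,b,m)$ of a side is defined as follows: $s$ and $t$ are the states at its tail and head; $o$ is $\downarrow$ if the tail is the parent and $\uparrow$ otherwise; $b$ is the bit of the parent; and $m=1$ exactly when the side is marked.

At a corner of kind $\kappa$, each of the two sides has a \emph{counter} in $\Z/(k(\kappa)-2)$. A side whose other end is a child with message $(c,\lambda)$ has counter $c$ and \emph{cargo} $\lambda$. A side whose other end is a parent $\kappa'$ has counter $b(\kappa')$ and no cargo. We call these \emph{child sides} and \emph{parent sides} of the corner.

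\begin{definition}[Legal Corner]
A corner is \emph{legal} if it satisfies the following.
\begin{enumerate}[label=(L\arabic*),nosep]
\item The incoming counter minus the outgoing counter is the entry $\varepsilon$ of its state.
\item If it has two child sides, their cargos are equal, except that when the counters are $2$ and $3$ the cargos need only be related by $\approx$.
\item If it has exactly one parent side, the counters are $0$ and $1$ in some order, and the cargo of the child side is the datum of the parent side.
\item If it has two parent sides, its kind is $\kappa_*$, and its incoming and outgoing sides have data $\nu_0$ and $\nu_1$. Such a corner is called a \emph{valley}.
\end{enumerate}
\end{definition}

Legality does not depend on the datum of a child side. At a vertex, call an edge \emph{turning} if the two edges next to it have equal counters.

\begin{lemma}\label{counter}
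Suppose that $k$ legal corners, whose kinds all have degree $k$, surround a vertex. Suppose also that the two corners along each edge agree on its counter and on whether it is a parent side. Then the edges can be numbered $e_1,\dots,e_k$, in either cyclic direction, so that $e_t$ has counter $c+(t-1)\eta$ for some $c$ and some $\eta=\pm1$. The turning edges are exactly $e_1$ and $e_k$, and every parent edge is one of these.
\end{lemma}

\begin{proof}
The counters form a closed walk of $k$ steps $\pm1$ in $\Z/(k-2)$. The sum of the steps is an odd multiple of $k-2$ of absolute value at most $k$, so it is $\pm(k-2)$. Exactly one step therefore differs from the others; place it between $e_k$ and $e_1$. The description of the turning edges follows. By (L3) and (L4), both neighbours of a parent edge with counter $b$ have counter $1-b$, so a parent edge is turning.
\end{proof}

We call the corner $x$ between $e_k$ and $e_1$ \emph{exceptional}, and write $x_t$ for the corner between $e_t$ and $e_{t+1}$. The corners $x$, $x_1$ and $x_{k-1}$ have the same unordered pair of counters. Each other pair of consecutive residues occurs at exactly one corner.

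\begin{lemma}\label{cargo}
In Lemma~\ref{counter}, suppose that all corners have the same kind, and that they agree on the kinds of the neighbouring vertices. Then the two sides along any parent edge have equal or fitting data.
\end{lemma}

\begin{proof}
Suppose that there is a parent edge, so that $x$, $x_1$ and $x_{k-1}$ have counters $0$ and $1$. Let $\lambda$ be the datum of the side of $x_1$ along $e_1$ if $e_1$ is a parent edge, and the cargo of $e_1$ otherwise. Define $\lambda'$ in the same way from $x_{k-1}$ and $e_k$.

By (L2) and (L3), $e_2$ has cargo $\lambda$ and $e_{k-1}$ has cargo $\lambda'$. Between these edges the cargo can change only at the unique corner with counters $2$ and $3$. Hence $\lambda\approx\lambda'$.

If there is one parent edge, (L3) at $x$ shows that $\lambda,\lambda'$ are the data of its two sides. They have the same entry $b$, so they are equal or fit. If there are two parent edges, then $x$ is a valley and $\lambda,\lambda'$ have different entries $b$. The one with entry $b$ therefore fits $\nu_b$, which is the datum of the side of $x$ glued to it.
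\end{proof}

Conversely, any legal corner can be the exceptional corner of any run.

\begin{lemma}\label{fan}
Let $x$ be a legal corner of kind $\kappa$, let $k=k(\kappa)$, and let $q_1,\dots,q_k$ be a run. Arrange $x$ and further corners $x_1,\dots,x_{k-1}$ of kind $\kappa$ around a vertex. Let $x_t$ have outgoing side $e_t$ and incoming side $e_{t+1}$, and let $x$ have outgoing side $e_k$ and incoming side $e_1$. Give $x_t$ the state
\[
(-\varepsilon_x,\ \chi_x-1,\ t-1\bmod 2,\ q_t,\ q_{t+1}).
\]
\begin{enumerate}[label=(\alph*),nosep]
\item The two states along $e_t$ form a junction with value $q_t$.
\item Suppose that each parent side of $x$ is glued to a side whose datum fits it. Then children of $\kappa$ can be placed at the far ends of $e_2,\dots,e_{k-1}$ so that all the corners $x_t$ are legal.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have (J2) at $e_1$, (J1) at $e_2,\dots,e_{k-1}$, and (J3) at $e_k$ because $k-2$ is odd.

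(b) By (P1) it suffices to choose messages. If $e_1$ has counter $c$, give $e_t$ the counter $c-(t-1)\varepsilon_x$. This agrees with the counter of $e_k$ and gives (L1). If $x$ has no parent side, give $e_2,\dots,e_{k-1}$ the cargo of $e_1$. Then $x_{k-1}$ has the same counters and cargos as $x$, and (L2) holds everywhere.

Otherwise define $\lambda,\lambda'$ as in the proof of Lemma~\ref{cargo}. The hypothesis gives $\lambda\approx\lambda'$. Use the cargo $\lambda$ up to the corner with counters $2$ and $3$, and $\lambda'$ after it.
\end{proof}

\section{Cyclic Tuples that Simulate Programs}

We first construct a decorated polygon that simulates $\Pi$ over an arbitrary palette. One choice of palette will then give a cyclic tuple, and another a convex tile.

\subsection{Base Construction}

A \emph{segment} is a sequence of between one and four consecutive legal corners, together with their sides, all unmarked, whose two outer sides are child sides. At the far ends of the outer sides we specify kinds but not states. There are finitely many segments. Every kind occurs in a one-corner segment: use counters $0$ and $1$ with equal cargos.

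A decorated polygon is \emph{universal} if all its corners are legal, it contains every segment, it has at least seven sides, and exactly one of its sides is marked.

\begin{proposition}\label{universal}
For every palette one can compute a universal polygon.
\end{proposition}

\begin{proof}
We extend each segment to a \emph{block}, that is, a path of legal corners that starts and ends at a valley.

Suppose that a path ends with a side from a parent of bit $b$ to a child. Give the child a state with $\varepsilon=2b-1$, using $s_*$ if $b=0$. This fixes the datum $\lambda$ of the last side. Continue to a child with message $(1-b,\lambda)$ and bit $0$, which exists by (P1). The corner just passed is legal. Repeat until the last three kinds have been chosen in this way and lie in $\K_0,\K_1,\K_2$, in this order. The last two receive the state $s_*$, so the side between them has datum $\nu_0$. The next message required is $(1,\nu_0)$. By (P2) we may continue to $\kappa_*$, with state $s_*$, along a side of datum $\nu_0$.

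Extend the segment backwards in the same way. A corner whose outgoing side leads to a parent of bit $b$ needs $\varepsilon=1-2b$. This time choose children of bit $1$, and again use $s_*$ whenever $\varepsilon=-1$. We reach a kind of bit $1$ in $\K_2$ that requires the message $(0,\nu_1)$. By (P2) it can be preceded by $\kappa_*$, along a side of datum $\nu_1$.

Take one block for each segment. Take one more block in which the last side of the segment is marked before the extension is carried out. Joining all the blocks cyclically at their valleys gives a universal polygon.
\end{proof}

Let $T$ be a universal polygon. A \emph{$T$-tiling} is a plane map with an identification of each face with $T$, reflections allowed, such that the corners at each vertex have a common kind $\kappa$ and their number is $k(\kappa)$.

\begin{proposition}\label{sound}
A $T$-tiling determines an orientation of the plane and a $\Pi$-labelling. In particular, if a $T$-tiling exists, then $\Pi$ has an infinite consistent path.
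\end{proposition}

\begin{proof}
Every edge is a parent edge at one of its ends. By Lemma~\ref{cargo}, its two sides have equal or fitting data. Equal data mean that the sides have the same direction and the same states at each end. By (L1), the edge is then turning at both ends. Fitting data mean that the sides have opposite directions. The edge is then turning at an end exactly when the two signs $\varepsilon$ there differ.

\textbf{Exclusion of equal data.} Fix a vertex and use the notation of Lemma~\ref{counter}. The edges $e_2,\dots,e_{k-1}$ are not turning, so their data fit and their junctions are of type (J1). Thus $x_1,\dots,x_{k-1}$ have a common entry $\chi$, and their entries $\pi$ alternate. As $k-2$ is odd, $\pi_{x_1}\ne\pi_{x_{k-1}}$.

The edge $e_1$ is turning. If its data fit, its junction is of type (J2) or (J3), so $\chi_x\ne\chi$. If they are equal, then $\chi_x=\chi$. The same holds for $e_k$. So if one of these edges has equal data, then both do, and $\pi_{x_1}=\pi_x=\pi_{x_{k-1}}$. This is a contradiction. Hence the data fit along every edge.

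\textbf{The labelling.} Adjacent faces direct their common edge oppositely. We can therefore orient the plane so that all boundaries run counterclockwise. Label each dart by $\ell(q)$, where $q$ is the value of the junction at its tail. By the definition of fitting, the two darts of each edge are labelled compatibly, and the marked labels are on the marked sides.

At a vertex, number the edges counterclockwise, so that $e_t$ is outgoing for $x_t$. We know that $\chi_x=\chi\pm1$. If $\chi_x=\chi-1$, then $e_1$ has type (J3) and $e_k$ has type (J2). These require $\pi_x=1$ and $\pi_x=0$, respectively. Hence $\chi_x=\chi+1$, so $e_1$ has type (J2) and $e_k$ has type (J3). The values along $e_1,\dots,e_k$ therefore form a run, and we have a $\Pi$-labelling. The last assertion follows from Lemma~\ref{rows}(c).
\end{proof}

\begin{proposition}\label{complete}
A consistent path $\tau_0,\dots,\tau_n$ gives discs $Z_0\subset\dots\subset Z_n$ made of copies of $T$, where $Z_0$ is one copy and each disc arises from the previous one by adding a corona. The corners at each vertex have a common kind $\kappa$. Their number is $k(\kappa)$ at interior vertices, and one or two at boundary vertices. An infinite consistent path gives a $T$-tiling.
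\end{proposition}

\begin{proof}
All copies will be directed counterclockwise. The boundary $R_i=\partial Z_i$ will be a row carrying $\tau_i$, with $\dS$-darts pointing outwards. Its plain vertices will lie in one tile of $Z_i$ and its seams in two. Consecutive rows will be related as in Lemma~\ref{rows}(b).

The brackets are determined row by row by (R4), and none arrives at $R_0$. Let $g_j$ record the nearest arriving brackets on either side, and let it be constant if none arrives. Apply the argument of Lemma~\ref{rows}(c) to the whole cyclic word of brackets. It shows that a matched pop erases exactly the brackets created by its push, and that no bracket of the stack concerned is present at an unmatched pop. Since the path is consistent, the condition on symbols in (R4) is never violated.

Along with $Z_i$ we construct a \emph{prepared fan} at each vertex of $R_i$. It consists of the missing corners with their states, and the $\dS$-darts between them with the kinds of their far ends. The sides of the missing corners are unmarked. All corners of the fan are legal, and its junction values form a run spelling the labels at the vertex.

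For $Z_0$ only Step 3 below is needed, with $w=0$ on all of $R_0$. The passage from $Z_i$ to $Z_{i+1}$ has three steps.

\textbf{Step 1: the new seams.} The far ends of the $\dS$-darts leaving $R_i$ will be the seams of $R_{i+1}$. Their degrees and the arriving brackets are known. Put $m=0$ on the horizontal edges at each seam, and choose $w$ as in (R2). This determines all labels at the seams.

At each seam, choose a legal corner $x$ whose outgoing side is the $\dN$-dart and whose incoming side is a child side. This is done as in the backward extension in Proposition~\ref{universal}. Choose a run for the labels at the seam, and assign states as in Lemma~\ref{fan}. The vertical edge now has junctions at both ends, with the labels of its two darts, so its sides fit. Lemma~\ref{fan}(b) completes the fan.

\textbf{Step 2: the new tiles.} Let $\delta,\delta'$ be consecutive $\dS$-darts leaving $R_i$. Between them lie the exceptional corner at the head of $\delta'$, one or two prepared corners on $R_i$, and the corner between $\dE$ and $\dN$ at the head of $\delta$. These corners are legal, their sides are unmarked, and the two outer sides are child sides. They form a segment, so we can attach a copy of $T$ that realizes them. Doing this for all consecutive pairs gives $Z_{i+1}$.

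\textbf{Step 3: the plain vertices.} The marked side of each new tile lies on $R_{i+1}$, and is neither its first nor its last side there. Put $m=1$ on that side only. Put $w=0$ before it and $w=1$ from it onwards. This agrees with Step 1, and determines allowed labels at every plain vertex.

At each plain vertex, let $x$ be the corner of the tile already present. Choose a run and assign states as in Lemma~\ref{fan}. Once this is done at all plain vertices, both sides of every edge of $R_{i+1}$ have data. These data fit, by Lemma~\ref{fan}(a) and the choice of labels. Lemma~\ref{fan}(b) now completes the fans at the plain vertices.

This finishes the induction. For an infinite path, each $Z_i$ lies in the interior of $Z_{i+1}$. Their union is therefore a plane map, and it is a $T$-tiling.
\end{proof}

\subsection{Proofs of Theorems~\ref{main} and~\ref{heesch}}

A cyclic tuple records only degrees. We need a palette for which agreement of degrees forces agreement of kinds.

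\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Pi=\Pi(M)$ and $L=|\Lambda|$.

\textbf{Construction of the palette.} The bit of a kind will be $0$ or $1$ according as its degree is $1$ or $3$ modulo $4$. Choose $K$ such that
\begin{equation}\label{harmonic}
\sum_{\substack{7\le k\le K\\ k\equiv r\ (\mathrm{mod}\ 4)}}\frac1k\ \ge\ 29L^3\qquad\text{for } r=1,3.
\end{equation}
Put $A=L\cdot K!$ and
\begin{align*}
\K_1&=\{(k,j): k\text{ odd},\ 7\le k\le K,\ 1\le j\le K!/k\},\\
\K_2&=\{k\text{ odd}: K<k\le K+4A\},\\
\K_0&=\{k\text{ odd}: 5A<k\le 5A+24AL\}.
\end{align*}
In each case the degree is $k$. The degree determines the class and the bit. Outside $\K_1$ it also determines the kind.

For a fixed $k\le K$, the kinds $(k,j)$ have altogether $(K!/k)(k-2)L\le A$ messages, and $\K_2$ has $A$ kinds of each bit. We can therefore satisfy (P1) on $\K_1$ in such a way that
\begin{equation}\label{disjoint}
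(k,j)\text{ and }(k,j')\text{ have no common child when }j\ne j'.
\end{equation}
A kind in $\K_2$ has at most $5AL$ messages, and $\K_0$ has $6AL$ kinds of each bit. Reserving one of them as $\kappa_*$, we can satisfy (P1) and (P2) on $\K_2$. Finally, a kind in $\K_0$ has at most $29AL^2$ messages. By \eqref{harmonic}, $\K_1$ has at least $29L^3K!=29AL^2$ kinds of each bit. So (P1) can be satisfied on $\K_0$ as well.

Let $T$ be a universal polygon for this palette, and let $\kk(M)$ be the cyclic tuple of the degrees of its corners. It has at least seven entries, all at least $7$, so the angle condition holds. If $M$ does not halt, Lemma~\ref{hooper} and Proposition~\ref{complete} give a $T$-tiling. Its dual is a homogeneous tiling of type $\kk(M)$.

\textbf{Recovery of the kinds.} Conversely, take a homogeneous tiling of type $\kk(M)$. Identify each face of the dual map with $T$ in any way that respects degrees. We claim that this is a $T$-tiling. Only vertices of class $1$ need attention.

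Let $v$ be such a vertex, of degree $k$. Its parent edges lead to class $0$ and its child edges to class $2$, so the kinds of its neighbours are well defined. By \eqref{disjoint}, the two corners at $v$ along a child edge have the same kind, and hence give the edge the same counter. The counter of a parent edge is the bit of its far end. Thus Lemma~\ref{counter} applies, and all parent edges are sides of the exceptional corner.

This corner is not a valley, because $\kappa_*\notin\K_1$. So $v$ has at most one parent edge. The child edges therefore link all $k$ corners at $v$, and these corners have the same kind. This proves the claim. By Proposition~\ref{sound} and Lemma~\ref{hooper}, $M$ does not halt.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{heesch}]
The faces dual to the vertices of the disc $Z_n$ form an $n$-layer patch; a boundary vertex of kind $\kappa$ is given a face of size $k(\kappa)$. Hence $\mathcal H(\kk(M))\ge n$ whenever $\Pi(M)$ has a consistent path with $n+1$ arcs.

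By Kleene's recursion theorem, there is a computable sequence of machines $M_0,M_1,\dots$ with the following behaviour. Write $d_j$ for $j$ plus the length of $\kk(M_j)$. The machine $M_j$ computes
\[
n_j=1+\max\{f(d):d\le d_{j+1}\}
\]
and tests whether $\Pi(M_j)$ has a consistent path with $n_j+1$ arcs. It halts if there is one, and runs forever otherwise.

If there were no such path, $M_j$ would run forever, and Lemma~\ref{hooper} would give an infinite consistent path. This is absurd. So the path exists and $M_j$ halts, which gives $n_j\le\mathcal H(\kk(M_j))<\infty$.

For $d\ge d_0$, take the largest $j$ with $d_j\le d$. Then $\kk(M_j)$ has length at most $d$, and $f(d)<n_j$ because $d<d_{j+1}$.
\end{proof}

\subsection{Passage to Convex Monotiles}

For a convex tile, the angles will record the classes and the side lengths will record the kinds. Let $(p_0,p_1,p_2)=(7,11,13)$, and give every kind in $\K_i$ the degree $p_i$. Let $\K_{i+1}$ be a copy of
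\[
\Z/(p_i-2)\times\Lambda\times\{0,1\},
\]
where $(c,\lambda,b)$ has bit $b$ and is a child of every kind in $\K_i$, with message $(c,\lambda)$. Add one further kind $\kappa_*$ to $\K_0$ to satisfy (P2). The \emph{type} of a side is the pair consisting of its parent kind and its child kind.

\begin{lemma}\label{shape}
For this palette one can compute a universal polygon $T$ and a convex polygon $P\subset\HH$ realizing it, with algebraic vertices, such that corners of class $i$ have angle $2\pi/p_i$, and two sides have equal length exactly when they have the same type.
\end{lemma}

\begin{proof}
Choose five distinct kinds $\kappa_1,\dots,\kappa_5\in\K_2$ with first coordinate $2$. Extend a one-corner segment of kind $\kappa_i$, with counters $0$ and $1$, to a block $B_i$ as in Proposition~\ref{universal}. Every other kind in $B_i$ is $\kappa_*$ or has first coordinate $0$ or $1$. So $B_i$ contains a side type $t_i$ that occurs in none of the other four blocks. Insert $B_1^hB_2^h\cdots B_5^h$ at a valley of a fixed universal polygon. The result $T_h$ is again universal. We show that it can be realized for large $h$.

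\textbf{A circumscribed polygon.} In a polygon circumscribed about a circle of radius $\rho$, the two points of tangency next to a corner of angle $\alpha$ subtend the central angle
\[
2\arcsin\bigl(\cos(\alpha/2)/\cosh\rho\bigr).
\]
As $\rho$ increases from $0$ to $\infty$, the sum of these angles over the corners of $T_h$ decreases from $\sum(\pi-\alpha)>2\pi$ to $0$. So there is a convex circumscribed polygon $P_0$ with the prescribed angles. The length of a side depends only on the angles at its ends, and hence only on its type.

\textbf{The closing condition.} Given a length $l_t$ for each side type $t$, draw the broken geodesic with these lengths and the prescribed angles. Let $G(l)\in\mathrm{PSL}_2(\mathbb R)$ carry its initial unit tangent vector to the one obtained after the last turn. The lengths $l^0$ of $P_0$ satisfy $G(l^0)=1$. Every nearby solution of $G(l)=1$ gives a convex polygon with the same angles.

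The derivative $V_t=\partial G/\partial l_t$ at $l^0$ is the sum of the unit-speed infinitesimal translations along the sides of type $t$. Under rotations about the centre of the circle, the Lie algebra splits into a fixed line and a rotating plane. A translation along a tangent line has nonzero components in both. In suitable linear coordinates, the translation along the side tangent at angular position $\theta$ is therefore
\[
X(\theta)=(\cos\theta,\sin\theta,1).
\]

Measure $\theta$ from a fixed side and let $h\to\infty$. Then $\rho\to\infty$, and the ratios of the central angles converge to positive limits. The part $B_i^h$ thus occupies an arc converging to an arc $J_i$ of positive length, and the $J_i$ have disjoint interiors. The copies of $B_i$ are equally spaced, and $t_i$ occurs a bounded number of times outside them. Hence $V_{t_i}/h$ converges to a positive multiple of $\int_{J_i}X(\theta)\,d\theta$.

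Any three of these five integrals are linearly independent. Otherwise a nonzero function $a\cos\theta+b\sin\theta+c$ would have a zero inside each of three of the arcs, whereas it has at most two zeros on the circle. So for large $h$, any three of $V_{t_1},\dots,V_{t_5}$ span the Lie algebra.

\textbf{Separation of the lengths.} It follows that $G^{-1}(1)$ is a manifold near $l^0$. Given types $t\ne t'$, three of the $t_i$ differ from both. The manifold therefore has a tangent vector at $l^0$ that changes $l_t$ and fixes $l_{t'}$. Near $l^0$, the equation $l_t=l_{t'}$ thus cuts out a closed nowhere dense subset of the manifold. A nearby point outside these finitely many subsets gives the required lengths.

For a given $h$, the existence of $P$ is a first-order statement about the Klein coordinates of its vertices, with real algebraic coefficients. By Tarski's decision procedure for real closed fields \cite{Tarski}, we can find an $h$ for which it holds, and then a solution in algebraic numbers.
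\end{proof}

\begin{proof}[Proof of Theorem~\ref{convex}]
Let $T$ and $P=P(M)$ be given by Lemma~\ref{shape} for the program $\Pi(M)$. Gluing copies of $P$ according to a $T$-tiling produces a complete simply connected hyperbolic surface, and hence a tiling of $\HH$.

Conversely, take any tiling by $P$, and identify each tile with $P$ by an isometry. Consider a point where $a_i$ corners of class $i$ meet, with not all $a_i$ zero. The sum $\sum_i a_i/p_i$ equals $1/2$ if the point lies inside a side of another tile, and equals $1$ otherwise. The first case is impossible, as the denominators are odd. In the second case, clearing denominators shows that $p_i$ divides $a_i$ for each $i$. So one $a_i$ equals $p_i$ and the others vanish. (This is the reciprocal-prime argument of \cite{Maiti}.)

The tiling is therefore edge-to-edge, and every vertex has a single class and the correct degree. Two sides along an edge have the same length, and hence the same type. The classes tell its two ends apart, so the kinds agree at both ends. We have a $T$-tiling. The first assertion now follows from Propositions~\ref{sound} and~\ref{complete} and Lemma~\ref{hooper}.

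Gluing copies of $P$ according to $Z_n$ gives a hyperbolic disc whose boundary angles are at most $4\pi/7<\pi$. Such a disc is isometric to a convex polygon in $\HH$. Thus $\mathcal H(P(M))\ge n$ whenever $\Pi(M)$ has a consistent path with $n+1$ arcs. The proof of Theorem~\ref{heesch} now applies, with the number of sides in place of the length.
\end{proof}

\section{Strongly Aperiodic Vertex Types}

\begin{lemma}\label{noperiod}
Some program has an infinite consistent path but no periodic one.
\end{lemma}

\begin{proof}
In a periodic path, consider one full period starting at a push. If the push is not matched within that period, the stack stays above its starting height throughout the period and ends higher. The push is then never matched. Consistency of a periodic path can therefore be checked on two periods.

If the lemma were false, a search through the closed paths of $\Pi(M)$ would succeed exactly when $M$ does not halt. The non-halting machines would then be recursively enumerable, which they are not.
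\end{proof}

\begin{proposition}\label{free}
Let $\Pi$ be as in Lemma~\ref{noperiod}, and let $T$ be a universal polygon for any palette. No infinite cyclic group acts on a $T$-tiling freely on the faces while preserving their identifications with $T$.
\end{proposition}

\begin{proof}
A generator $\gamma$ of such a group preserves the orientation and the labelling given by Proposition~\ref{sound}. By Lemma~\ref{rows}, the map $R\mapsto R^+$ is injective, and every vertical edge joins a row to its successor. A row that is not a successor has no seams, so it bounds a face. Since the plane map is connected, the rows form a single sequence $(R_n)$, indexed by $\mathbb N$, by a finite cyclic group, or by $\Z$.

In the first case $\gamma$ fixes the face bounded by $R_0$, which is excluded. In the second case the arcs $\tau(R_n)$ form a periodic consistent path, which is also excluded. In the third case $\gamma R_n=R_{n+t}$ for some $t$, and $t\ne0$ would again give a periodic consistent path.

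So $\gamma$ moves every row along itself, and it fixes no edge of a row. The number $m_n$ of $\langle\gamma\rangle$-orbits of edges of $R_n$ is thus finite and positive. By Lemma~\ref{rows}, distinct edges of $R_n$ are the $\dW$-sides of distinct faces, and each of these faces has at least two sides on $R_{n+1}$. As the action on faces is free, $m_{n+1}\ge2m_n$ for all $n\in\Z$. Letting $n\to-\infty$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{aperiodic} for vertex types]
Apply the construction in the proof of Theorem~\ref{main} to the program of Lemma~\ref{noperiod}. The resulting tuple admits a homogeneous tiling. Suppose that a tiling of this type has a symmetry $\gamma$ of infinite order. Vertex stabilizers are finite, so $\langle\gamma\rangle$ acts freely on the faces of the dual map. Identify one face in each orbit with $T$, respecting degrees, and transport these identifications by $\gamma$. We showed that every such choice is a $T$-tiling. This contradicts Proposition~\ref{free}.
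\end{proof}

\subsection{Strongly Aperiodic Convex Monotiles}

\begin{proof}[Proof of Theorem~\ref{aperiodic} for convex monotiles]
Apply Lemma~\ref{shape} to the same program. The resulting polygon $P$ tiles $\HH$. A compact polygon has finitely many symmetries, so a symmetry of infinite order of a tiling generates a group acting freely on the tiles. We may therefore identify the tiles with $P$ equivariantly. By the proof of Theorem~\ref{convex}, the result is a $T$-tiling, contrary to Proposition~\ref{free}.
\end{proof}

\end{document}
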